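# Orthosymplectic Donaldson–Thomas theory and Gopakumar–Vafa invariants

Claude

*Autonomous unpublished manuscript*

**Abstract.** The intrinsic Donaldson–Thomas theory of Bu, Ibáñez Núñez and Kinjo attaches invariants to moduli stacks that do not come from linear categories. We prove a Gromov–Witten/Donaldson–Thomas correspondence for invariants of this kind.

For every smooth projective Calabi–Yau threefold and every curve class, we determine the Euler characteristics of the motivic Donaldson–Thomas invariants of orthogonal and symplectic one-dimensional sheaves. Their generating series are infinite products whose exponents are Gopakumar–Vafa invariants. Symplectic sheaves detect only genus zero and genus one, while orthogonal sheaves detect genus $g$ with weight $4^g$.

**Contents.** 1. Introduction. 2. The invariants. 3. Virtual cycles. 4. Reduction to local curves. 5. The correspondence.

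## 1 Introduction

**1.1.1.** Donaldson–Thomas invariants owe much of their importance to the fact that they compute Gromov–Witten invariants. This was conjectured by Maulik, Nekrasov, Okounkov and Pandharipande [MNOP], and proved for all Calabi–Yau threefolds by Pardon [Par].

Bu, Ibáñez Núñez and Kinjo [BIK] have extended the definition of Donaldson–Thomas invariants to general $(-1)$-shifted symplectic stacks. On a compact Calabi–Yau threefold, the basic non-linear examples are the stacks of orthogonal and symplectic objects studied by Bu [Bu2]. One would like to know what the new invariants count, and whether they too are governed by Gromov–Witten theory. We answer this question for objects supported on curves.

**1.1.2. The linear case.** Let $X$ be a smooth projective Calabi–Yau threefold. Its Gromov–Witten invariants are equivalent to its *Gopakumar–Vafa invariants* $n_{g,\beta}$. These are integers, and for each curve class $\beta$ they vanish for large $g$ [IP, DIW]. If $P_{n,\beta}$ denote the stable pair invariants of Pandharipande and Thomas [PT], then Pardon's theorem reads

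$$\log\sum_{n,\beta}P_{n,\beta}\,(-q)^nQ^\beta=\sum_{\beta>0}\sum_{g\ge0}\sum_{k\ge1}\frac{n_{g,\beta}}{k}\,(2-q^k-q^{-k})^{g-1}\,Q^{k\beta}. \tag{1.1}$$

**1.1.3. The orthosymplectic case.** A pure one-dimensional sheaf $F$ on $X$ has a dual $\mathbb DF=\mathcal Ext^2(F,\omega_X)$. An *orthogonal* or *symplectic* structure on $F$ is a symmetric or antisymmetric isomorphism $F\simeq\mathbb DF$. For example, an orthogonal line bundle on a smooth curve is a theta characteristic.

Semistable sheaves with such a structure form $(-1)$-shifted symplectic stacks $\mathcal M^+$ and $\mathcal M^-$. Let $Z^+_X$ and $Z^-_X$ be the generating series, over curve classes, of the Euler characteristics of their motivic invariants $\mathrm{DT}^{(0),\mathrm{mot}}$ from [BIK, §6.2]. The precise definition, in §2.1, involves no choice of stability measure or orientation.

**1.1.4. Theorem.** *For every smooth projective Calabi–Yau threefold $X$,*

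$$Z_X^-=\prod_{\beta>0}\bigl(1-Q^{2\beta}\bigr)^{-\frac14n_{0,\beta}-n_{1,\beta}},\qquad Z_X^+\,Z_X^-=\prod_{\beta>0}\left(\frac{1+Q^\beta}{1-Q^\beta}\right)^{\frac12\sum_g4^g\,n_{g,\beta}}.$$

We prove a stronger statement, Theorem 5.1.2, which holds at each point of the Chow variety and allows $X$ to be quasi-projective.

**1.1.5. Consequences.** Both series are deformation invariant, since the $n_{g,\beta}$ are. This is not apparent from their definition.

The first formula interprets the genus one invariants in terms of sheaves. Once $n_{0,\beta}$ is known, counting symplectic sheaves is equivalent to counting elliptic curves. This may be compared with Katz's description of $n_{0,\beta}$ by stable sheaves [Kat].

For primitive $\beta$, the second formula says that the coefficient of $Q^\beta$ in $\log Z_X^+$ is $\sum_g4^gn_{g,\beta}$. This is the number of theta characteristics that one would find if $X$ contained exactly $n_{g,\beta}$ smooth curves of genus $g$. The actual curves may be singular, non-reduced and obstructed.

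**1.1.6. The proof.** In §2, we add flags to the sheaves and express the invariants through Behrend functions of Deligne–Mumford stacks. In §3, we deform a neighbourhood of a curve by volume-preserving regluing, so that the general nearby curve is smooth. An index formula then recovers the invariants from virtual multiplicities at these smooth curves.

In §4, we deduce that an identity between such invariants holds everywhere once it holds for the resolved conifold and for local elliptic curves. No computation in higher genus is needed, because double covers of an elliptic curve already have every positive genus. In §5, we check the identity in these cases, where it reduces to classical identities of theta functions.

**1.1.7. Related work.** Reducing to smooth curves by transversality and then inducting on multiplicities is the strategy of Ionel and Parker [IP]. The use of regluing to achieve transversality in complex geometry is due to Pardon [Par]; see also Karpov and Thimm [KT] for fourfolds. Pardon's theorem does not apply directly here, since our invariants are not defined by virtual classes and they need the Calabi–Yau condition throughout the deformation.

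Rigidifying one-dimensional sheaves along a divisor follows Toda [Tod]. The virtual classes of §3.2 are a form of those of Chang and Li [CL]. Their symmetric version was studied by Jiang [Jia] and by Kuhn, Liu and Thimm [KLT]. The point count in §5.2 borrows from Hua [Hua] and from Mozgovoy and Schiffmann [MS].

**1.1.8. Scope.** We do not treat objects of positive rank. Also, the Euler characteristic of a motivic invariant can differ from the Behrend-weighted invariant of [BIK, §6.1] when stabilizers are disconnected. For the function $x^4$ on $\mathbb A^1/\mu_2$, they are $2$ and $3$, respectively, and only the former agrees with the count for $x^4-x^2$. Our theorem concerns the former.

**1.1.9. Conventions.**

- We work over $\mathbb C$. A *Calabi–Yau threefold* is a smooth quasi-projective threefold, possibly disconnected, with a volume form $\Omega$. Analytic threefolds occur only as members of the families in §§3–4.
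- A *cycle* is an effective compact $1$-cycle. Functions on cycles are multiplied by convolution, and $\Psi_k$ is the pushforward along $\gamma\mapsto k\gamma$. Integration against the Euler characteristic sends constructible functions to series in $Q^\beta$. It respects products, and turns $\Psi_k$ into $Q^\beta\mapsto Q^{k\beta}$.
- The Behrend function [Beh] is denoted by $\nu$. Functions on Deligne–Mumford stacks are pushed forward using the orbifold Euler characteristic.
- The weight polynomial is denoted by $w$. It is a ring homomorphism from monodromic motives to $\mathbb Q(t)$, with $w(\mathbb L^{1/2})=-t$. Its value at $t=1$, when finite, is the Euler characteristic.

## 2 The invariants

### 2.1 Self-dual sheaves

**2.1.1. The stacks.** Let $X$ be a Calabi–Yau threefold. Let $\mathcal M$ be the stack of compactly supported sheaves $F$ of dimension at most one, with $\chi(F)=0$ and $\chi(F')\le0$ for all subsheaves $F'$. Let $\mathcal M^+$ and $\mathcal M^-$ be the stacks of such sheaves with an orthogonal or a symplectic structure. We call these *self-dual* sheaves.

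The stack $\mathcal M$ is $(-1)$-shifted symplectic [BD]. So is $\mathcal M^\pm$, as the fixed locus of a symplectic involution [Bu2]. Its tangent complex is the skew-adjoint part of $R\mathrm{Hom}(F,F)[1]$. All three stacks have good moduli spaces that are proper over the Chow variety; see [Bu3] for fixed loci. Closed points are polystable sheaves, and their stabilizers are products of groups $\mathrm{GL}$, $\mathrm O$ and $\mathrm{Sp}$.

**2.1.2. Symmetry.** A torus acting on a self-dual sheaf splits it as $F_0\oplus\bigoplus_i(G_i\oplus\mathbb DG_i)$. A non-zero weight space of the tangent complex is a sum of complexes $R\mathrm{Hom}(F',F'')[1]$ and of symmetric or antisymmetric parts of complexes $R\mathrm{Hom}(\mathbb DG,G)[1]$. By Riemann–Roch, these have Euler characteristics $0$ and $\pm4\chi(G)=0$. In particular, stacks of filtered points have virtual dimension zero.

Bu's integral identity [Bu1, Theorem 4.2.2] states that $\mathrm{gr}_!\,\mathrm{ev}_1^*(\nu^{\mathrm{mot}})=\mathbb L^{\operatorname{vdim}\mathrm{Filt}/2}\,\nu^{\mathrm{mot}}$. Here $\nu^{\mathrm{mot}}$ is the motivic Behrend function of an oriented stack [BBBJ], and the stack of graded points has the induced orientation. In our case this becomes

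$$\mathrm{gr}_!\,\mathrm{ev}_1^*(\nu^{\mathrm{mot}})=\nu^{\mathrm{mot}}. \tag{2.1}$$

**2.1.3. Neutral orientations.** An orientation is a square root $K^{1/2}$ of the canonical bundle. We call it *neutral* if all stabilizers act trivially on it.

By §2.1.2, identity components of stabilizers act trivially on $K$. At each point, $K$ is the square of a character, and component groups are generated by involutions. Hence the whole stabilizer acts trivially, and $K$ descends to the good moduli space. Neutral orientations therefore exist Zariski locally on the good moduli space, and they are unique up to isomorphism over each of its points.

The orientation induced on a stack of graded points is again neutral. Indeed, it differs from $K^{1/2}$ by the determinant of the positive weight part of the tangent complex. The eigenspaces of an involution on that part have Euler characteristic zero, by §2.1.2.

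**2.1.4. Local motives.** For a closed point $x$ of $\mathcal M^\pm$, let $\mathcal M^\pm_x$ be the fibre through $x$ of the map to the good moduli space. Using a neutral orientation, put

$$A^\pm(x)=w\int_{\mathcal M_x^\pm}\nu^{\mathrm{mot}}.$$

Define $A(x)$ in the same way for $\mathcal M$. Functions on polystable sheaves form a convolution algebra under direct sum. Functions on self-dual polystable sheaves form a module over it, through $(G,F)\mapsto G\oplus\mathbb DG\oplus F$. Define $\epsilon$ and $\epsilon^\pm$ by

$$A=\exp(\epsilon),\qquad A^\pm=\exp(\epsilon/2)\cdot\epsilon^\pm. \tag{2.2}$$

A *face* over $x$ is a decomposition $\alpha$ of the form $x=x_0\oplus\bigoplus_{i=1}^r(x_i\oplus\mathbb Dx_i)$, with $x_1,\dots,x_r\ne0$, taken up to the $2^rr!$ signed permutations. It has a torus $T_\alpha=\mathbb G_m^r$ and a stack $\mathcal M_\alpha=\mathcal M^\pm_{x_0}\times\prod_i\mathcal M_{x_i}$. Write

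$$A_\alpha=A^\pm(x_0)\prod_iA(x_i),\qquad\epsilon_\alpha=\epsilon^\pm(x_0)\prod_i\epsilon(x_i).$$

Then (2.2) is equivalent to

$$A_\alpha=\int_{\alpha\to\alpha'}\epsilon_{\alpha'}, \tag{2.3}$$

where the integral is the sum over refinements of $\alpha$, each divided by its number of automorphisms.

**2.1.5. Lemma.** *For every stability measure $\mu$, we have $\epsilon^\pm(x)=w\int_{\mathcal M^\pm_x}\epsilon^{(0)}(\mu)\cdot\nu^{\mathrm{mot}}$, where $\epsilon^{(0)}(\mu)$ is the epsilon motive of* [BIK].

*Proof.* Every special face in the sense of [BIK] comes from a weight decomposition, so it is among the faces above. Theorem 5.2.8 of [BIK] expresses the unit motive as a sum over special cones $\sigma$. The term for $\sigma$ is $\mu(\sigma)$ times the Hall induction of the epsilon motive of the span of $\sigma$.

Apply this to the stack of each face, and integrate against $\nu^{\mathrm{mot}}$. By (2.1), Hall induction does not change the integral. Moreover, the measures of the cones in a face add up to $1$. Hence the integrals of the epsilon motives, taken to be zero on non-special faces, satisfy (2.3). This system is triangular, so it has only one solution. ∎

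**2.1.6. The invariants.** Proposition 2.2.4 below shows that $\epsilon^\pm(x)$ is regular at $t=1$, and that its value is constructible in $x$. Let $Z^\pm$ be the pushforward of this function from the good moduli space to the Chow variety. The series $Z^\pm_X$ is its integral.

By Lemma 2.1.5, we are taking the Euler characteristic of $\mathrm{DT}^{(0),\mathrm{mot}}$ fibre by fibre over the good moduli space. This is why a global orientation is unnecessary.

### 2.2 Flags

**2.2.1. Flag spaces.** Fix a cycle $\gamma$, and an effective divisor $D$ that meets each component of $\gamma$ in a non-empty finite set. We work over cycles near $\gamma$ and near its summands. A sheaf $F$ with cycle $\gamma$ gives a vector space $V=H^0(F|_D)$ of dimension $k=D\cdot\gamma$.

For each $k$, fix rational numbers $\theta_1>\dots>\theta_k$ with no non-trivial relation whose coefficients lie in $\{0,\pm1\}$. They define a relatively ample line bundle $\ell$ on the bundle of complete flags in $V$ over $\mathcal M^\pm$. Let $\mathcal F^\pm$ be the open substack where the Hilbert–Mumford inequality for $\ell$ holds for all filtrations in $\mathcal M^\pm$. By geometric invariant theory, it has a good moduli space that is projective over that of $\mathcal M^\pm$.

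Suppose that an automorphism of a flagged sheaf has an eigenvalue other than $\pm1$, with generalized eigensheaf $G$. The flag splits along the eigenspaces. It is therefore fixed by the cocharacter with weights $1,-1$ on $G,\mathbb DG$ and weight $0$ elsewhere. This cocharacter has non-zero weight on $\ell$, so the flagged sheaf is unstable. It follows that $\mathcal F^\pm$ is a Deligne–Mumford stack, proper over the Chow variety, and that all its automorphisms are involutions.

The inertia stack of $\mathcal F^\pm$ is thus a disjoint union of pieces $\mathcal I_\eta$, where $\eta\in\{\pm1\}^k$ records the action of the involution on the steps of the flag. Each $\mathcal I_\eta$ is open in a product of two flag bundles over $\mathcal M^\pm\times\mathcal M^\pm$. Let $d_\eta$ be its relative dimension.

For $\mathcal M$, choose instead weights with sum zero and no vanishing proper subsum. Semistable flagged sheaves then have only scalar automorphisms. Choosing a non-zero vector in the first step of the flag gives an algebraic space $\mathcal F$, smooth over $\mathcal M$ and proper over the Chow variety.

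We call $\mathcal F$ and the $\mathcal I_\eta$ *flag spaces*.

**2.2.2. Lemma.** *For a closed point $x$ of $\mathcal M^\pm$,*

$$w\int_{\mathcal F^\pm_x}\nu^{\mathrm{mot}}_{\mathcal M^\pm}=\int_\alpha w\bigl(\mathrm{Fl}(V)^{\mathrm{ss}}(T_\alpha)\bigr)\cdot\epsilon_\alpha,$$

*where $\alpha$ runs over faces over $x$, and $(-)^{\mathrm{ss}}(T_\alpha)$ is the semistable locus for $T_\alpha$. The same holds for $\mathcal F$, using decompositions $x=\bigoplus x_i$, with an extra factor $t^2-1$ on the right.*

*Proof.* We prove a more general formula. Let $\alpha$ be a face and $R$ a component of $\mathrm{Fl}(V)^{T_\alpha}$. Let $\mathcal R\to\mathcal M_\alpha$ be the associated bundle, linearized by $\ell$ twisted by a rational combination of determinants of weight spaces of $V$. We claim that

$$w\int_{\mathcal R^{\mathrm{ss}}}\nu^{\mathrm{mot}}=\int_{\alpha\to\alpha'}w\bigl(R^{\mathrm{ss}}(T_{\alpha'})\bigr)\cdot\epsilon_{\alpha'}. \tag{2.4}$$

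We use descending induction on $\dim T_\alpha$. If $T_\alpha$ acts non-trivially on the linearization, both sides vanish.

Otherwise, use the Kempf–Ness stratification [Kir], for the norm given by the sum of squares of the weights on $V$. An unstable stratum of $\mathcal R$ is indexed by a rational cocharacter $\lambda$ outside $T_\alpha$ and a component $R'$ of $R^\lambda$. It consists of the filtered points whose associated graded point lies in $\mathcal R'^{\,\mathrm{ss}}$, for the linearization shifted by $\lambda$. Let $d$ be the rank of the attracting bundle of $R'$ in $R$. By (2.1),

$$w(R)\,A_\alpha=w\int_{\mathcal R^{\mathrm{ss}}}\nu^{\mathrm{mot}}+\sum_{\lambda,R'}t^{2d}\,w\int_{\mathcal R'^{\,\mathrm{ss}}}\nu^{\mathrm{mot}}.$$

The stratification of $R$ for the torus $T_{\alpha'}$ gives

$$w(R)=w\bigl(R^{\mathrm{ss}}(T_{\alpha'})\bigr)+\sum_{\lambda\text{ in }T_{\alpha'},\,R'}t^{2d}\,w\bigl(R'^{\,\mathrm{ss}}(T_{\alpha'})\bigr).$$

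Multiply the second equation by $\epsilon_{\alpha'}$ and integrate over $\alpha'$. By (2.3), the left-hand sides then agree. Each $\lambda$ strictly refines $\alpha$, so the sums over $\lambda$ agree by induction. This proves (2.4). The argument for $\mathcal M$ is the same. ∎

**2.2.3. Lemma.** *The left-hand side of Lemma 2.2.2 is regular at $t=1$, with value*

$$\sum_\eta(-1)^{d_\eta}\,\chi\bigl((\mathcal I_\eta)_x,\nu_{\mathcal I_\eta}\bigr).$$

*Proof.* The Hodge realization of $\nu^{\mathrm{mot}}$ is the class of the sheaf of vanishing cycles of [BBBJ]. Since $\mathcal F^\pm_x$ is Deligne–Mumford, the value at $t=1$ is the compactly supported Euler characteristic of this sheaf. That is the orbifold integral, over the inertia stack, of the trace of the automorphism $g$ on the stalk.

Choose a $g$-equivariant critical chart $(\mathcal U,f)$. The sheaf is $\phi_f$ twisted by the local system that compares $K^{1/2}$ with $K_{\mathcal U}$. By neutrality, $g$ acts on this local system by $(-1)^{\dim\mathcal U-\dim\mathcal U^g}$. By the Lefschetz formula, its trace on $\phi_f$ is $(-1)^{\dim\mathcal U}(1-\chi(\mathrm{MF}^g))$, where $\mathrm{MF}$ is the Milnor fibre.

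The product is the Behrend function of the fixed stack $\mathcal M^\pm\times\mathcal M^\pm$. Its pullback to $\mathcal I_\eta$ is $(-1)^{d_\eta}\nu_{\mathcal I_\eta}$. ∎

**2.2.4. Proposition.** *The functions $(t^2-1)\epsilon$ and $\epsilon^\pm$ are regular at $t=1$, with constructible values. On cycles with $D\cdot\gamma=k$, the function $Z^\pm$ is a polynomial in the functions $\pi_*\nu_M$ and $\Psi_2\pi_*\nu_M$, where $M$ runs over flag spaces and $\pi$ is the cycle map. Its coefficients are rational numbers independent of $X$ and $D$.*

*Proof.* By the argument of §2.2.1, $T_\alpha$ acts on $\mathrm{Fl}(V)^{\mathrm{ss}}(T_\alpha)$ with finite stabilizers. In the linear case, this holds modulo scalars. So in both cases, the coefficient of $\epsilon_\alpha$ in Lemma 2.2.2 is a polynomial divisible by $(t^2-1)^{\dim T_\alpha}$. It depends only on the dimensions of the weight spaces of $V$.

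The trivial decomposition contributes $w(\mathrm{Fl}(V))$ times $\epsilon^\pm(x)$ or $(t^2-1)\epsilon(x)$, and $w(\mathrm{Fl}(V))$ has the value $k!$ at $t=1$. We solve for this term by induction on $k$, using Lemma 2.2.3. For $\mathcal F$, the left-hand side at $t=1$ is simply $\pm\chi(\mathcal F_x,\nu_{\mathcal F})$. ∎

## 3 Virtual cycles

### 3.1 Regular families

**3.1.1. Families.** A *family* consists of a holomorphic submersion $\mathcal X\to B$ of relative dimension three over a manifold, a fibrewise volume form, a cycle $\gamma$ in the fibre $X_0$, and a relative divisor $D$ meeting $\gamma$ as in §2.2.1. We work with germs along the support $C$ of $\gamma$. Let $\mathcal Z\to B$ be the germ at $\gamma$ of the relative cycle space [Bar].

Let $C'\subset X_b$ be a compact reduced curve, with normalization $u\colon\widetilde C\to X_b$. Let $N$ be the quotient of $u^*TX_b/T\widetilde C$ by its torsion. Let $N'\subset u_*N$ consist of the sections whose values along each fibre of $u$ come from a single tangent vector of $X_b$.

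The family is *regular* if the Kodaira–Spencer map $T_bB\to H^1(C',N')$ is surjective for the support $C'$ of every cycle in $\mathcal Z$.

**3.1.2. Lemma.** *In a regular family, every irreducible component $\Lambda$ of $\mathcal Z$ has dimension at most $\dim B$. If equality holds, then its general cycle has smooth support.*

*Proof.* Near a general point of $\Lambda$, the supports have a simultaneous normalization, and their singular points and the preimages of these form sections. A tangent vector to $\Lambda$ therefore maps to the kernel of $T_bB\to H^1(N')$.

A vertical tangent vector gives a section of $N'$. At a general point of $\Lambda$, this section determines the vector, since distinct points of a fibre are distinct cycles. Hence $\dim\Lambda\le\dim B+\chi(N')$.

As the canonical bundle is trivial, $\chi(N)$ is minus the length of the torsion removed. So it is negative unless $u$ is an immersion. If $u$ identifies two points, the tangent space of dimension $3$ cannot surject onto two fibres of $N$, and $N'\ne u_*N$. Thus $\chi(N')\le0$, with equality only if $u$ is an embedding. ∎

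**3.1.3. Regluing.** Choose a smooth point on each component of $C$, away from $D$. Around each, choose fibrewise coordinates $(z,x,y)$, with $|z|<2$, such that $C=\{x=y=0\}$ and $\Omega=dz\,dx\,dy$. Consider $1$-forms $\alpha$ on these charts with coefficients in $\mathbb C[z^{\pm1},x,y]$. The vector field $v_\alpha$ defined by $\iota_{v_\alpha}\Omega=d\alpha$ preserves $\Omega$.

Cut a thin neighbourhood of $C$ along the hypersurfaces $|z|=1$, and glue it back by the time one flow of $v_\alpha$. For a finite-dimensional space $B_1$ of forms, this produces a family over a neighbourhood of $0$ in $B\times B_1$.

Each form also defines a *period* of nearby cycles, computed in the inner charts:

$$a_\alpha(\gamma')=\oint_{\gamma'\cap\{|z|=1/2\}}\alpha.$$

We write $a\colon\mathcal Z\to B_1^\vee$ for the resulting map. It is additive in the cycle.

**3.1.4. Lemma.** *If $B_1$ contains a certain finite-dimensional space, depending only on $\gamma$ and the charts of $X_0$, then the reglued family is regular and the map $\mathcal Z\to B_1^\vee\times B\times B_1$ is finite.*

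*Proof.* Let $\mathcal C\to\mathcal Z$ be the first-order neighbourhood of the support of the universal cycle. Locally, this support satisfies the monic equations of its linear projections. At $\gamma$, these equations generate an ideal containing a fixed power of the ideal of $C$. So the fibre $\mathcal C_\gamma$ lies in an infinitesimal neighbourhood $C_j$ of $C$, with $j$ independent of the family.

The complement in $C_j$ of the chosen points is affine. Hence $H^1(C_j,\Omega^1_{X_0})$ is spanned by the polar parts of finitely many forms $\alpha$. Take these to lie in $B_1$.

At each point of the base, the Kodaira–Spencer cocycle in the direction $\alpha$ is $v_{\alpha'}$, where $\alpha'$ is the average of $\alpha$ along the gluing flow. At the origin, $\alpha'=\alpha$. Since $H^1$ is right exact on curves, Nakayama's lemma shows that the $\alpha'$ span $H^1(\mathcal C_{\gamma'},\Omega^1_{X_b})$ for all nearby $\gamma'$.

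The map $\alpha\mapsto v_\alpha|_{C'}\in N'$ is a first-order differential operator, so it factors through $\Omega^1_{X_b}|_{\mathcal C_{\gamma'}}$. It is surjective at smooth points of $C'$. It is therefore surjective on $H^1$, which we may compute in the Zariski topology. This proves regularity.

The periods of the forms $z^{-i}x^jy^l\,dz$ are the Taylor coefficients of the power sums of the branches of a cycle. They determine a nearby cycle in $X_0$, as each of its components meets a chart. By noetherianity, finitely many of them cut out the point $\gamma$. This gives finiteness. ∎

### 3.2 Moduli spaces in families

**3.2.1. Moduli problems.** A *moduli problem* $M$ is a finite product of spaces of stable pairs and flag spaces, with a positive integer attached to each factor. The map $\pi$ to the cycle space is the sum of the cycles of the factors, weighted by these integers.

The definition makes sense in a family, with products taken over $B$. Compactly supported analytic sheaves have versal deformations [ST], and we obtain the global properties that we need by algebraization, as follows.

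In a chart of §3.1.3, a pure sheaf is a vector bundle on the $z$-disc with commuting endomorphisms $x,y$. Its periods are integrals of traces. They are therefore functions on the moduli space, even where this is non-reduced. Choose enough periods that $\mathcal Z\to\mathbb C^r\times B$ is finite.

The image in $\mathbb C^r\times\mathcal X$ of the universal support is proper over the germ $\mathbb C^r\times B$. Its fibres are curves on which $D$ is ample. Its infinitesimal neighbourhoods are thus projective schemes over the noetherian local ring of this germ. By boundedness, one of these neighbourhoods supports the whole universal sheaf. The moduli space is then the locus of objects on this projective scheme whose periods equal the coordinates of $\mathbb C^r$.

The usual constructions by geometric invariant theory now apply over this ring. They show that $M$ is a Deligne–Mumford stack, proper over $\mathcal Z$. They also give a closed embedding $M\subset Y\times B$, where $Y$ is a separated smooth orbifold to which the periods extend. Let $I$ be the ideal of $M$.

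**3.2.2. Charts.** The stack $M$ is smooth over a product $\mathcal S$ of stacks of sheaves, self-dual sheaves and stable pairs. The Atiyah class defines an obstruction theory $\mathbb E\to\mathrm L_{\mathcal S/B}$ [BF, HT], and Serre duality makes it symmetric. For a coherent sheaf $J$ on $M$, we obtain a natural map

$$\mathcal Ext^1(\mathrm L_{M/B},J)\longrightarrow\mathcal Ext^1(\mathbb E,J)\simeq\mathcal H^0(\mathbb E\otimes J)\longrightarrow\Omega_{M/B}\otimes J.$$

Let $o\in\Omega_{M/B}\otimes I/I^2$ be the image of the class of the first-order neighbourhood of $M$.

A *chart* is a local relative $1$-form $\omega$ on $Y\times B$ whose zero scheme is $M$, whose class is $o$, and which satisfies $d\omega\equiv0$ modulo $I$. Its derivative along $M$ is a symmetric map $H\colon TY\to T^*Y$, with cokernel $\Omega_{M/B}$.

Charts exist near every point. On a miniversal deformation of a point of $\mathcal S$, represent $\mathbb E$ by a minimal self-dual complex $E^{-2}\to E^{-1}\to E^0\to E^1$. Then $E^0$ is the cotangent bundle of the minimal smooth ambient space, and $E^{-1}=(E^0)^\vee$ surjects onto the conormal sheaf. Lifting this surjection gives a $1$-form. Its exterior derivative vanishes on its zero scheme because $E^{-1}\to E^0$ is symmetric. Pull this form back along the smooth map from $M$, and add $\sum y_i\,dy_i$ in the remaining coordinates of $Y$.

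**3.2.3. The virtual class.** A chart embeds the normal cone of $M$ in $Y\times B$ into $T^*Y|_M$. Two charts have the same class $o$, so they differ by

$$\omega'\equiv\omega+H(\xi)\pmod{I^2},\qquad\xi\in I\cdot TY. \tag{3.1}$$

The bundle $TY$ acts on the normal cone, and the embedding turns this action into translation by $H$. By (3.1), the two embeddings differ by a motion along $TY$-orbits. Every invariant subspace of the cone, and every invariant function on such a subspace, therefore has the same image under both.

In particular, there is a global cone $\mathfrak C\subset T^*Y|_M$. We define

$$[M]^{\mathrm{vir}}=0^![\mathfrak C]\in H^{\mathrm{BM}}_{2\dim B}(M;\mathbb Q).$$

Comparing two embeddings through their product shows that this is independent of $Y$. It also commutes with restriction to submanifolds of $B$. Indeed, Vistoli's rational equivalence on the normal cone is canonical and $TY$-invariant, so its images in $T^*Y$ glue. This is the argument of Chang and Li [CL].

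In a regular family, Lemma 3.1.2 gives

$$\pi_*[M]^{\mathrm{vir}}=\sum_\Lambda m_\Lambda(M)\,[\Lambda]$$

for unique rational *multiplicities* $m_\Lambda(M)$. From now on, a *component* of $\mathcal Z$ means one of dimension $\dim B$.

### 3.3 The index formula

**3.3.1. Indices.** Let $X$ be a Calabi–Yau threefold with a cycle $\gamma$. Reglue it using a space $B$ of forms as in Lemma 3.1.4. We obtain a regular family with a finite map

$$(a,b)\colon\mathcal Z\longrightarrow B^\vee\times B=T^*B^\vee.$$

We identify conic Lagrangian cycles with constructible functions, by sending the conormal variety of $V$ to the signed Euler obstruction $(-1)^{\dim V}\mathrm{Eu}_V$.

Given a component $\Lambda$, push it forward to $T^*B^\vee$ and take its limit under $b\mapsto b/\varepsilon$ as $\varepsilon\to0$. Discard any components of the limit that are not Lagrangian. Let $\operatorname{ind}(\Lambda)$ be the value at $a(\gamma)$ of the resulting function. We note two properties.

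1. If $\Lambda$ is a section of $\mathcal Z\to B$, then the limit is a cotangent fibre, and $\operatorname{ind}(\Lambda)=1$.
2. Multiplying all cycles of $\Lambda$ by $m$ gives a component through $m\gamma$ with the same index, since this only rescales $B^\vee$.

**3.3.2. Theorem.** *For every moduli problem $M$, with fibre $M_0$ over $0\in B$,*

$$(\pi_*\nu_{M_0})(\gamma)=\sum_\Lambda m_\Lambda(M)\cdot\operatorname{ind}(\Lambda).$$

*Proof.* Charts of $M$ restrict to charts of $M_0$, which are almost closed forms. By Behrend [Beh, §4], the cone $\mathfrak C_0\subset T^*Y$ of $M_0$ is Lagrangian and corresponds to $\nu_{M_0}$.

*Step 1: first-order obstructions.* For $\alpha\in B$ and a chart $\omega$, put $\kappa(\alpha)=\partial_\alpha\omega|_{M_0}$. Its class in $\Omega_{M_0}$ is the obstruction to extending the universal object in the direction $\alpha$. We compute it on a smooth locally closed subvariety $V$ of one factor of $M_0$.

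The obstruction is the contraction of the Atiyah class $\mathrm{At}$ with $[v_\alpha]\in H^1(TX)$. Its Serre pairing with a tangent vector $\xi\in\mathrm{Ext}^1$ is the integral of $\operatorname{tr}(\xi\circ\mathrm{At})\wedge[\iota_{v_\alpha}\Omega]$. Now $\operatorname{tr}(\xi\circ\mathrm{At})$ is the contraction of $\xi$ with $\mathrm{ch}_2$ of the universal object on $X\times V$. Up to sign, this $\mathrm{ch}_2$ is the class of the universal cycle. So if $s$ is the velocity of the cycle, the pairing is a fixed non-zero multiple of

$$\oint\iota_s\iota_{v_\alpha}\Omega=\oint\iota_s\,d\alpha=da_\alpha(\xi).$$

Rescaling the Serre pairing on each factor of $M$ does not change the virtual class. We may therefore assume that $\kappa(\alpha)+da_\alpha$ restricts to zero on every smooth subvariety of $M_0$. Translation by this form then preserves each component of $\mathfrak C_0$, because these components are conormal varieties. Thus

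$$\{(\zeta+\kappa(\alpha),\alpha):\zeta\in\mathfrak C_0\}=\{(\zeta-da_\alpha,\alpha):\zeta\in\mathfrak C_0\} \tag{3.2}$$

as cycles in $T^*Y\times B$. The subspace on the left is independent of the chart, since $\mathfrak C_0$ is invariant under the image of $H$.

*Step 2: a degeneration.* Let $\mathcal D\to\mathbb C$ be the deformation of $Y$ to the normal cone of $M_0$, with parameter $\varepsilon$. The form $\omega(y,\varepsilon\alpha)/\varepsilon$ is regular on $\mathcal D\times B$. Its zero scheme $W$ does not depend on the chart.

The equations of $W$ express the generators $\omega(y,0)/\varepsilon$ of $\mathcal O_{\mathcal D}$ in terms of $y,\alpha,\varepsilon$. Hence $W$ is closed in $Y\times B\times\mathbb C$, and proper over $T^*B^\vee\times\mathbb C$ in the region considered. For $\varepsilon\ne0$, its fibre is $M$ with $b$ rescaled to $b/\varepsilon$.

For a vector field $\partial$ on $Y$, the field $\varepsilon\partial$ is regular on $\mathcal D$. It acts on the normal cone of $W$ in $\mathcal D\times B$ as translation by $H(\partial)$. Dividing (3.1) by $\varepsilon$ shows that the construction of §3.2.3 applies to this cone. We obtain a virtual class on $W$, compatible with restriction to the fibres.

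For $\varepsilon\ne0$, it restricts to $[M]^{\mathrm{vir}}$. At $\varepsilon=0$, a chart identifies the fibre of $\mathcal D\times B$ with $\mathfrak C_0\times B$, and the form with $\zeta+\kappa(\alpha)$. So the restriction is the refined intersection of (3.2) with the zero section. Equivalently, it is the refined pullback of $\mathfrak C_0$ along

$$Y\times B\longrightarrow T^*Y,\qquad(y,\alpha)\longmapsto da_\alpha(y).$$

*Step 3: pushing forward.* The image of this last class in $T^*B^\vee$ is by definition the direct image under $a$ of the Lagrangian cycle $\mathfrak C_0$. It is supported on an isotropic set, and it corresponds to $a_*\nu_{M_0}$ by the direct image theorem [KS, §9.4]. The theorem also holds for orbifolds (compare [MT]). Indeed, the map $a$ factors through the coarse space, and for $U/\Gamma$ both direct images to the coarse space are $1/|\Gamma|$ times those from $U$.

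The image of the special fibre of $W$ therefore has dimension at most $\dim B$. So the virtual class of $W$ pushes forward to the closure of its part over $\varepsilon\ne0$. Restricting to $\varepsilon=0$, we find that the limit of $\sum_\Lambda m_\Lambda(M)\,(a,b)_*[\Lambda]$ is the cycle of $a_*\nu_{M_0}$. Evaluating at $a(\gamma)$ proves the theorem. ∎

## 4 Reduction to local curves

### 4.1 Universal multiplicities

**4.1.1. Invariants.** An *invariant* $\delta$ assigns to each value of $D\cdot\gamma$ a rational linear combination of moduli problems. We allow infinite combinations if only finitely many terms are non-empty in any given family. By linearity, $\delta$ has a function $\delta_X$ on the cycles of each Calabi–Yau threefold, and multiplicities $m_\Lambda(\delta)$ in each regular family. Theorem 3.3.2 relates the two.

We call $\delta$ *connected* if $\delta_X$ is always independent of $D$ and vanishes on cycles with disconnected support. Connected invariants are closed under linear combinations and under the $\Psi_k$.

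Let $P_n$ be the space of stable pairs with Euler characteristic $n$, and put $\mathrm{PT}=\sum_n(-q)^n\,\pi_*\nu_{P_n}$. The functions $\mathrm{PT}$ and $Z^\pm$ are multiplicative on disjoint cycles. Hence the coefficients of $\log\mathrm{PT}$ are connected invariants. So are $\log Z^\pm$, by Proposition 2.2.4.

**4.1.2. Types.** By Lemma 3.1.2, the general cycle of a component is $\sum m_iC_i$, with the $C_i$ smooth and disjoint. Its *type* is the list of pairs $(g_i,m_i)$, where $g_i$ is the genus of $C_i$. Its *size* is $\sum m_i^2$. We say that $\delta$ *vanishes in a type* if $m_\Lambda(\delta)=0$ for all components of that type in all regular families.

Suppose that $\gamma$ itself has smooth support $C$, and that the family is regular. Then deformations of $C$ are unobstructed. Since $\chi(N)=0$, they form a smooth component $S$ of $\mathcal Z$.

Every other component has smaller size. To see this, write its general cycle as $\sum m_{ij}C_{ij}$, where $C_{ij}$ converges to $k_{ij}C_i$. Then $m_i=\sum_jm_{ij}k_{ij}$, so $\sum_jm_{ij}^2\le m_i^2$. Equality holds only for a single curve with $k_{ij}=1$. Also, if $C$ is disconnected, so is every nearby cycle.

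**4.1.3. Lemma.** *Let $\delta$ be a connected invariant.*

1. *It vanishes in all disconnected types.*
2. *Suppose that it vanishes in all types $(g,m')$ with $m'<m$. Then its multiplicity along a component of type $(g,m)$ is a number $d_{g,m}$ depending only on $g$ and $m$. This number is $\delta_X(mC)$, where $X$ is the total space of any rank two bundle $N$ on a genus $g$ curve $C$ with $\det N=K_C$ and $H^0(N)=0$.*

*Proof.* Let $\gamma$ be a cycle with smooth support, of the type in question. In (1), we use induction on the size. In both cases, we may then assume that $\delta$ has multiplicity zero along every component through $\gamma$ other than $S$. So its virtual cycle in any regular family is $d\,[S]$, for some $d$.

If one regular family is a restriction of another, then $S$ restricts transversally. By §3.2.3, the two values of $d$ agree. Any two regular families with the same central fibre can be compared in this way: reglue both with the same space $B_1$, and restrict to $0\times B_1$. So $d$ depends only on the germ of $(X_0,\gamma,D)$. It is locally constant when this germ varies, because every family extends to a regular one.

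The germ deforms to the normal bundle of $C$, with the volume form rescaled, and $D$ becomes a union of fibres. Curves of a given genus, equipped with a rank two bundle of determinant $K_C$ and a divisor of given degree, form a connected stack. We may therefore assume that $X_0$ is a disjoint union of total spaces of bundles with $H^0(N)=0$. Such bundles exist: take $L\oplus K_CL^{-1}$ with $L$ general of degree $g-1$.

Now $X_0$ is algebraic and $S$ is a section. Theorem 3.3.2 gives $d=\delta_{X_0}(\gamma)$. This is independent of $D$, and it is zero if $C$ is disconnected. ∎

### 4.2 The criterion

**4.2.1. Test threefolds.** Let $X_{\mathrm{con}}$ be the total space of $\mathcal O(-1)^{\oplus2}$ on $C=\mathbb P^1$. For $p\ge0$, let $X_p$ be the total space of $L\oplus L^{-1}$ on an elliptic curve $C$, where $\deg L=p$. We take $L$ trivial when $p=0$.

The torus acting with weights $1,-1$ on the two summands preserves $\Omega$, and its only fixed cycles are the $nC$. So for our functions, the value at $nC$ equals the integral over all cycles of degree $n$.

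The Behrend-weighted invariants of stable pairs agree with those defined by localization for this torus ([LQ]; see [BP, Proposition 3.7]). The latter are known for all local curves; see Monavari [Mon]. In particular,

$$\mathrm{PT}(X_{\mathrm{con}})=\prod_{j\ge1}(1-q^jQ)^j,\qquad\mathrm{PT}(X_p)=\sum_\lambda q^{\,p\,c(\lambda)}\bigl((-1)^pQ\bigr)^{|\lambda|}. \tag{4.1}$$

Here $\lambda$ runs over partitions, and $c(\lambda)$ is the sum of the contents of its boxes. The second formula holds for any $L$ of degree $p$. We also use that a smooth curve of genus $g$ with $H^0(N)=0$ contributes $(2-q-q^{-1})^{g-1}$ in degree one [PT].

**4.2.2. Theorem.** *Let $\delta$ be a connected invariant whose function vanishes at all cycles $nC$ in $X_{\mathrm{con}}$ and in all $X_p$. Then $\delta_X=0$ for every Calabi–Yau threefold $X$.*

*Proof.* By Theorem 3.3.2 and Lemma 4.1.3, it suffices to prove that $d_{g,m}=0$ for all $g$, by induction on $m$. Assume this for smaller multiplicities. On each test threefold, use one space $B$ of forms that is large enough for the cycles $C$, $2C$, $mC$ and $2mC$.

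*Step 1: genus zero and one.* At the cycle $C$, the only component is $S$. The index formula for $\log\mathrm{PT}$ and (4.1) show that $\operatorname{ind}(S)=\pm1$. At $mC$, every component other than $mS$ is disconnected or has multiplicity less than $m$. The index formula for $\delta$ now gives $d_{0,m}=d_{1,m}=0$.

*Step 2: the component $nS$ for $X_p$.* For a given $n$, we compute the multiplicity along $nS$ of any connected invariant, without an induction hypothesis.

Include in $B$ enough forms $z^{-j}h(x,y)\,dz$ with $h$ quadratic. They preserve $C$, and deform its normal bundle versally among bundles with trivial determinant. So a general point of $S$ is an elliptic curve $C'$ with normal bundle $L'\oplus L'^{-1}$, where $L'$ has degree zero and $L'^{\,k}$ is non-trivial for $1\le k\le n$.

At a general point of $nS$, the map $\mathcal Z\to B$ is then a local isomorphism. The multiplicity is the virtual count at the isolated cycle $nC'$.

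In the total space of $L'\oplus L'^{-1}$, the only cycle of degree $n$ is $nC'$. Hence the cycle stays isolated when we deform to the normal bundle, and also when we vary $(C',L')$. The multiplicity therefore equals the value of the invariant at $nC'$ in this total space. In particular, it is independent of $p$.

*Step 3: double covers.* Let $e_g(p)$ be the sum of the indices of the components of type $(g,1)$ through $2C$ in $X_p$. Apply the index formula to $\log\mathrm{PT}$ at $2C$. By Lemma 4.1.3, Step 2 and (4.1),

$$q^p+q^{-p}-\tfrac12=\pm\tfrac32+\sum_ge_g(p)\,(2-q-q^{-1})^{g-1}.$$

Thus $e_g(p)=0$ for $g>p+1$, and $e_{p+1}(p)=\pm1$ for $p\ge1$.

*Step 4: conclusion.* A component of connected type through $2mC$ is either $2mS$, or $m$ times a component from Step 3, or has multiplicity less than $m$. Let $c$ be the multiplicity of $\delta$ along $2mS$, which is independent of $p$ by Step 2. Using §3.3.1(2) and Step 1, the index formula for $\delta$ at $2mC$ reads

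$$0=\pm c+\sum_{g=2}^{p+1}e_g(p)\,d_{g,m}.$$

Taking $p=0$ gives $c=0$. Taking $p=1,2,\dots$ in turn gives $d_{p+1,m}=0$. ∎

## 5 The correspondence

### 5.1 The local statement

**5.1.1. Local Gopakumar–Vafa invariants.** On any Calabi–Yau threefold, define functions $n(q)$, $r$ and $s$ on cycles by

$$\log\mathrm{PT}=\sum_{k\ge1}\frac1k\,\frac{\Psi_k\,n(q^k)}{2-q^k-q^{-k}},\qquad\log Z^-=\sum_{k\ge1}\frac{\Psi_k\,r}{k},\qquad\log(Z^+Z^-)=\sum_{k\text{ odd}}\frac{\Psi_k\,s}{k}.$$

Here $n(q)=\sum_jn^{[j]}q^j$ takes values in Laurent series. By Möbius inversion, $n^{[j]}$, $r$ and $s$ are connected invariants.

**5.1.2. Theorem.** *At every cycle in every Calabi–Yau threefold, $n(q)$ is a Laurent polynomial of the form $\sum_{g\ge0}n_g\,(2-q-q^{-1})^g$, and*

$$r=\Psi_2\bigl(\tfrac14n_0+n_1\bigr),\qquad s=\sum_g4^g\,n_g.$$

Integrating over the Chow variety and comparing with (1.1) gives Theorem 1.1.4.

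**5.1.3. Reduction.** The first assertion says that $n^{[j]}-n^{[-j]}=0$ for all $j$. Given this, we have

$$n_0=n^{[0]}+2\sum_{j<0}n^{[j]},\qquad n_1=-\sum_{j<0}j^2n^{[j]},\qquad\sum_g4^gn_g=n^{[0]}+2\sum_{j<0}(-1)^jn^{[j]}.$$

The right-hand sides are connected invariants, since $P_n$ is empty for $n\ll0$ in any given family. So the theorem asserts the vanishing of certain connected invariants. By Theorem 4.2.2, it remains to prove it for the generating series of $X_{\mathrm{con}}$ and $X_p$.

For $X_{\mathrm{con}}$, the series $n(q)$ equals $Q$ by (4.1). We must show that

$$Z^-=(1-Q^2)^{-1/4},\qquad Z^+=(1+Q)\,Z^-. \tag{5.1}$$

For $X_p$, the coefficients of $\mathrm{PT}(q;Q)$ are Laurent polynomials invariant under $q\mapsto q^{-1}$. Thus $n(q)=(2-q-q^{-1})\,\tilde n(q)$, with $\tilde n$ of the same kind. It follows that $n_0=0$, $n_1=\tilde n(1)$ and $\sum4^gn_g=4\tilde n(-1)$. The theorem becomes

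$$Z^-=\mathrm{PT}(1;Q^2),\qquad Z^+\,(Z^-)^3=\mathrm{PT}(-1;Q)^4.$$

Write

$$P(z)=\prod_{j\ge1}(1-z^j)^{-1},\qquad\psi(z)=\sum_{j\ge0}z^{j(j+1)/2},\qquad\varphi(z)=\sum_{j\in\mathbb Z}z^{j^2}.$$

Removing a domino from a partition changes the parity of $c(\lambda)$, and staircases have $c(\lambda)=0$. The decomposition into $2$-core and $2$-quotient therefore gives

$$\mathrm{PT}(-1;Q)=\psi((-1)^pQ)\,P((-1)^pQ^2)^2.$$

So for $X_p$ we must show that

$$Z^-=P\bigl((-1)^pQ^2\bigr),\qquad Z^+=\psi\bigl((-1)^pQ\bigr)^4\,(Z^-)^5. \tag{5.2}$$

On these threefolds we will use explicit global neutral orientations, which induce the product orientations on faces. The proofs of §2.2 then apply to the whole stacks in place of the fibres $\mathcal M_x$. So if $A(Q)$ and $A^\pm(Q)$ denote the series of total integrals of $\nu^{\mathrm{mot}}$, we have

$$Z^\pm=A^\pm(Q)\big/A(Q^2)^{1/2}\ \big|_{t=1}. \tag{5.3}$$

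**5.1.4. The conifold.** Every object of $\mathcal M$ is a sum of copies of $\mathcal O_C(-1)$. The stacks are therefore unions of $B\mathrm{GL}(n)$, $B\mathrm O(n)$ and $B\mathrm{Sp}(n)$.

An involution with eigenspaces of dimensions $n_1,n_2$ acts on the canonical orientation of these smooth stacks by $(-1)^{n_1n_2}$. So this orientation is neutral except for $B\mathrm O(2k)$, where we twist it by the determinant. With $y=-t$, the orders of the finite classical groups give

$$A=\sum_k\frac{y^kQ^k}{\prod_{i=1}^k(y^{2i}-1)},\qquad A^-=\sum_k\frac{y^kQ^{2k}}{\prod_{i=1}^k(y^{4i}-1)},\qquad A^+=(1+Q)\,A^-.$$

By Euler's identity,

$$\log A^-(Q)-\tfrac12\log A(Q^2)=\sum_{j\ge1}\frac{(-yQ^2)^j}{2j\,(y^{2j}+1)}.$$

At $y=-1$ this is $-\frac14\log(1-Q^2)$, which proves (5.1).

### 5.2 Local elliptic curves

**5.2.1. Higgs bundles.** A pure sheaf on $X_p$ is a bundle $E$ on $C$ with commuting maps to $E\otimes L$ and $E\otimes L^{-1}$. A self-dual structure is a form on $E$ for which both maps are self-adjoint.

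Let $\mathcal H^\pm_{n,\mathrm{ss}}$ be the stack of semistable pairs $(E,x)$, where $E$ is orthogonal or symplectic of rank $n$ and $x\colon E\to E\otimes L$ is self-adjoint. Its virtual dimension is $d_n=pn(n\pm1)/2$.

For $p>0$, semistability forces the second map to vanish, and $\mathcal M^\pm$ is the union of the smooth stacks $\mathcal H^\pm_{n,\mathrm{ss}}$. For $p=0$, it is the union of their $(-1)$-shifted cotangent stacks. Dimensional reduction ([Dav, Theorem A.1], [Kin]) then identifies the integral of $\nu^{\mathrm{mot}}$ with the normalized class of the base.

In both cases, the determinant of the cotangent complex of $\mathcal H^\pm_{n,\mathrm{ss}}$ is an orientation. An involution with eigenbundles of ranks $n_1,n_2$ acts on it by $(-1)^{pn_1n_2}$. So it is neutral unless $p$ is odd, $n$ is even and the form is orthogonal. In that case we twist it by the local system of orientations of a fibre of $E$. With this twist understood,

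$$A^\pm=\sum_n(-t)^{-d_n}\,w(\mathcal H^\pm_{n,\mathrm{ss}})\,Q^n. \tag{5.4}$$

**5.2.2. Removing semistability.** Fix a bound on the rank, and take $N$ large. Let $\mathcal H^\pm$ be the stack of all self-dual pairs $(E,x)$ for which the Harder–Narasimhan slopes of $E$ lie in $[-N,N]$. Let $\mathcal H$ be its linear analogue, in all degrees. Let $\mathcal H_{>0}$, $\mathcal H_{\mathrm{ss}}$ and $\mathcal H_{<0}$ be the loci in $\mathcal H$ where the slopes of the *pair* are positive, zero and negative.

The slopes of $E$ differ from those of the pair by a bounded amount. So a pair lies in $\mathcal H$ exactly when its positive and negative parts do. Extensions between the parts are unobstructed, by Serre duality and $p\ge0$. The generating series in rank and degree therefore satisfy

$$w(\mathcal H)=w(\mathcal H_{>0})\,w(\mathcal H_{\mathrm{ss}})\,w(\mathcal H_{<0}),\qquad w(\mathcal H^\pm)=w(\mathcal H_{>0})\,w(\mathcal H^\pm_{\mathrm{ss}}),$$

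up to a power of $t$ in each term.

We show below that $w(\mathcal H)$ vanishes at $t=1$ in each positive rank and each degree. By induction on the rank, so do its three factors. Hence $A=1$ at $t=1$. By (5.3), $Z^\pm$ is the value at $t=1$ of (5.4), with $\mathcal H^\pm$ in place of $\mathcal H^\pm_{\mathrm{ss}}$.

**5.2.3. Factorization.** We compute $w$ by counting points over finite fields $\mathbb F_{\mathsf q}$ of large characteristic. The counts will be rational functions of the Frobenius eigenvalues $\rho,\bar\rho$ of $C$. The weight polynomial is obtained by setting both equal to $t$.

On an elliptic curve, the Harder–Narasimhan filtration of $E$ splits, compatibly with any form, so that $E=\bigoplus E_\mu$. Fix its numerical type. The components $E_\mu\to E_{\mu'}\otimes L$ of $x$ with $\mu'\ne\mu-p$ contribute a constant power of $\mathsf q$. So do the automorphisms that raise the slope. It remains to count graded bundles with maps $E_\mu\to E_{\mu-p}\otimes L$.

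By Atiyah's classification, semistable bundles of a given slope are equivalent to torsion sheaves on a copy of $C$. For each class of slopes modulo $p$, we are therefore counting representations of a quiver in torsion sheaves. The quiver has type $A$ if $p>0$, and is a single loop if $p=0$.

This count is an Euler product over closed points up to duality. A local factor is a sum over representations of the quiver over the residue field, equipped with a form where appropriate. The term for a representation with automorphism group $G$ is the number of nilpotent elements of $\operatorname{Lie}G$, divided by $|G|$.

This ratio is unchanged on passing to the reductive quotient of $G$. By Krull–Schmidt, that quotient is a product over the indecomposable representations. Hence the whole count is a product over indecomposables up to duality, and *each factor counts semistable bundles of one slope, with no field $x$*. These bundles carry a form if the indecomposable is self-dual, and no structure otherwise.

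For $p=0$, the indecomposables also have an eigenvalue in $\mathbb A^1$. The Euler product over $\mathbb A^1$ is a plethystic power with exponent $t^2$. It does not change the value at $t=1$ of a series that is regular there. We may thus take the eigenvalue to be zero.

There is then one self-dual indecomposable of each length $l\ge1$. If $l$ is odd or $p=0$, its factor counts bundles of slope zero with a form of the given sign. Otherwise, it counts bundles of slope $p/2$ with an $L$-valued form of the given sign. In either case, a bundle of rank $k$ contributes to rank $kl$.

**5.2.4. The factors.** For a connected reductive group over $\mathbb F_{\mathsf q}$, the number of nilpotent elements of its Lie algebra equals the number of its rational maximal tori. So counting semistable bundles amounts to counting polystable bundles with a maximal torus of automorphisms. For $\mathrm{GL}(k)$ or $\mathrm{Sp}(2k)$, with Weyl group $W$, the result is

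$$\frac1{|W|}\sum_{\sigma\in W}\frac{\det(1-\rho\sigma)\det(1-\bar\rho\sigma)}{\det(\mathsf q-\sigma)}.$$

At $t=1$, this is the average of $\det(1-\sigma)$ over $W$.

For $\mathrm{GL}(k)$ with $k>0$, the average is $0$. This proves the vanishing used in §5.2.2, and shows that only self-dual indecomposables contribute. For $\mathrm{Sp}(2k)$, the average is $1$. So symplectic bundles have the series $1/(1-Q^2)$.

Changing the sign of the form affects only the local factors at the four self-dual stable bundles. For each of $\mathrm{Sp}(2k)$, $\mathrm O(2k)$ and $\mathrm O(2k+1)$, the sum over rational forms of the ratio in §5.2.3 is $\mathsf q^{k^2}/\prod_{i=1}^k(\mathsf q^{2i}-1)$. So each of the four points whose multiplicity space is orthogonal contributes an extra factor $1+Q^{\text{rank}}$.

For integral slope, the four bundles are line bundles, and their forms are symmetric. For slope $p/2$ with $p$ odd, they have rank two. The one with determinant $L$ has an antisymmetric form, and the other three have symmetric forms.

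Finally, the twist of §5.2.1 weights a bundle by its discriminant. Only the factors with $l$ odd are affected, as the remaining summands of $E$ are hyperbolic. Odd multiplicities at the four points now cancel. In rank $2k$, we obtain the average of $\det(1-\sigma)$ over signed permutations, weighted by the product of the signs. This character occurs in the exterior algebra of the reflection representation only for $k\le1$, and the resulting series is $1-Q^2$.

The factor of length $l$, at $t=1$, is thus as follows.

| | symplectic | orthogonal | twisted orthogonal ($p$ odd) |
|---|---|---|---|
| $l$ odd or $p$ even | $\dfrac1{1-Q^{2l}}$ | $\dfrac{(1+Q^l)^4}{1-Q^{2l}}$ | $1-Q^{2l}$ |
| $l$ even and $p$ odd | $\dfrac{1+Q^{2l}}{1-Q^{4l}}$ | $\dfrac{(1+Q^{2l})^3}{1-Q^{4l}}$ | $\dfrac{(1+Q^{2l})^3}{1-Q^{4l}}$ |

**5.2.5. Proof of Theorem 5.1.2.** It remains to verify (5.2), inserting the signs $(-1)^{d_n}$ from (5.4).

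In the symplectic case, every factor equals $1/(1-Q^{2l})$, and the sign is $(-1)^{pn/2}$. So $Z^-=P((-1)^pQ^2)$, as required.

In the orthogonal case with $p$ even, there are no signs, and $Z^+=Z^-\prod_l(1+Q^l)^4$. This agrees with (5.2) by Gauss's formula $\psi(Q)=P(Q)/P(Q^2)^2$.

Now let $p$ be odd. Put $y=iQ$ and $f_k=\prod_{j\ge1}(1-y^{kj})$, so that $Z^-=1/f_2$. Let $U$ and $U'$ be the products over $l$ of the orthogonal and twisted orthogonal factors, with $y$ in place of $Q$. Since $\varphi(y)=f_2\prod_{l\text{ odd}}(1+y^l)^2$, we have

$$U=\varphi(y)^2\,\frac{f_8^2}{f_2^3f_4^2},\qquad U'=\frac{f_2f_8^2}{f_4^4}.$$

The monomial $(-1)^{d_n}Q^n$ equals $y^n$ for even $n$, and $iy^n$ for odd $n$. Hence $Z^+=U'+i\,U_{\mathrm{odd}}$, where $U_{\mathrm{odd}}$ is the odd part of $U$. We use the classical identities

$$\psi(z)^2=\varphi(z)\,\psi(z^2),\qquad\varphi(z)^2=\varphi(z^2)^2+4z\,\psi(z^4)^2,$$

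together with the product formulae

$$\varphi(-y^2)=f_2^2/f_4,\qquad\psi(-y^2)=f_2f_8/f_4,\qquad\psi(y^4)=f_8^2/f_4.$$

The second identity shows that the odd part of $\varphi(y)^2$ is $4y\,\psi(y^4)^2$. Therefore

$$Z^+=\frac{f_2f_8^2}{f_4^4}+4iy\,\frac{f_8^6}{f_2^3f_4^4}.$$

On the other hand, $-Q=iy$, and

$$\psi(iy)^4\,(Z^-)^5=\frac{\psi(-y^2)^2}{f_2^5}\Bigl(\varphi(-y^2)^2+4iy\,\psi(y^4)^2\Bigr)=\frac{f_2f_8^2}{f_4^4}+4iy\,\frac{f_8^6}{f_2^3f_4^4}.$$

The two expressions agree. This proves (5.2), and hence Theorems 5.1.2 and 1.1.4. ∎
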